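\documentclass{article}

\usepackage[hmargin=3.5cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tL}{\widetilde{L}}

\title{On the rigidity of symplectic foliations \\ containing a sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The main result extends McDuff's classification of rational and ruled symplectic $4$-manifolds to arbitrary cooriented codimension $1$ symplectic foliations on closed $5$-manifolds.
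Suppose that one leaf, compact or not, contains a symplectic sphere of non-negative self-intersection.
Then either the foliation is a fibration over the circle with rational fibers, or it is pulled back from a foliated $3$-manifold by a map whose fibers are spheres or nodal pairs of spheres.
The leafwise symplectic form is not assumed to have a closed extension, so that there is no a priori area bound for pseudo-holomorphic curves moving from leaf to leaf.
As a first application, we prove Novikov's theorem for these foliations.
As a second one, we determine which foliations of closed spin $5$-manifolds with a leaf $\bS^2\times\Sigma_g$, $g\geq 1$, come from a Poisson structure.
\end{abstract}


\section{Introduction}
\label{sec:intro}

Codimension $1$ foliations of closed $3$-manifolds are governed by two classical theorems.
By Reeb stability, a single spherical leaf determines the whole foliation.
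By Novikov's theorem \cite{Nov}, a contractible closed transversal, or a leaf that is not $\pi_1$-injective, forces a compact leaf.
Much less remains in higher dimensions.
Global stability holds for compact leaves with vanishing first Betti number \cite{Thu74}, but Meigniez \cite{Mei} showed that every closed manifold of dimension at least $4$ and Euler characteristic zero has a foliation with all leaves dense.

It is then natural to put more structure on the leaves.
A \textbf{symplectic foliation} is a smooth foliation $\cF$ together with a smooth leafwise $2$-form $\omega$ which is symplectic on every leaf; this is the same as a regular Poisson structure.
In codimension $1$, it is called \textbf{strong} if $\omega$ extends to a closed $2$-form on the ambient manifold.

Strong symplectic foliations are well suited to pseudo-holomorphic curves, because the area of a leafwise curve does not change when the curve is moved to nearby leaves.
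Gironella, Niederkr\"uger and Toussaint \cite{GNT} used this to exclude certain higher dimensional vanishing cycles, although Novikov's theorem itself fails for strong foliations in dimension $5$ by an example of Venugopalan \cite{Ven}.
More recently, Gironella and Yu \cite{GY} proved a Reeb stability theorem for confoliations.
They start from the spheres in a compact leaf with an $\bS^2$-factor and follow them, along an arc, to any other point of the manifold.
The area is controlled there by a symplectic semi-filling or cobordism, which every strong foliation has.

\smallskip

Many symplectic foliations are not strong, for instance Mitsumatsu's foliation of $\bS^5$ \cite{Mit}, or the product of $\bS^2$ with the Reeb foliation.
For these, the area of a curve can go to infinity as the leaf changes, and Gromov compactness no longer applies.
Presas and Venugopalan \cite{PV} dealt with this in the study of the foliated fillings of one particular contact foliation.
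They also point out that basic facts from the strong case, such as the compactness of families of exceptional spheres, are not available in general.

The question we answer is whether the most basic global consequence of the theory of pseudo-holomorphic spheres survives in this generality.
Namely, McDuff \cite{McD90} proved that a closed symplectic $4$-manifold containing an embedded symplectic sphere of non-negative self-intersection is \textbf{rational or ruled}, i.e.\ it is $\CP^2$ or a possibly blown-up $\bS^2$-bundle over a surface.
(The simply connected ones are called \textbf{rational}.)
\emph{What can be said of a symplectic foliation if such a sphere lies in just one of its leaves?}

Unless otherwise stated, $M$ is a closed connected $5$-manifold, and foliations are cooriented and of codimension $1$.


\subsection{A classification theorem}

\begin{thm}
\label{thm:main}
Let $(\cF,\omega)$ be a symplectic foliation on $M$.
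Assume that some leaf contains an embedded symplectic sphere $S$ with $S\cdot S\geq 0$.
Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
    \item\label{item:rational} The leaves are the fibers of a fibration $M\to\bS^1$, and they are rational.
    \item\label{item:ruled} We have $S\cdot S=0$, and there are a closed oriented topological $3$-manifold $N$, a cooriented topological foliation $\cG$ of $N$, a possibly empty link $\Delta\subset N$ transverse to $\cG$, and a continuous surjection $\pi\colon M\to N$ such that:
    \begin{enumerate}[label=(\roman*)]
        \item the leaves of $\cF$ are the preimages of the leaves of $\cG$;
        \item $N\setminus\Delta$ has a smooth structure for which $\cG$ is smooth and $\pi$ is a smooth bundle, with fibers symplectic spheres of self-intersection $0$;
        \item each fiber over $\Delta$ is the union of two symplectic spheres of self-intersection $-1$, meeting transversely and positively in one point.
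    \end{enumerate}
\end{enumerate}
\end{thm}

Both cases occur, and every foliation of a closed oriented $3$-manifold appears as $\cG$; see Section~\ref{sec:realization}.
To our knowledge the statement is new even for strong foliations.

\smallskip

The proof starts from the idea of \cite{GY} of following the spheres of one leaf along an arc.
In its unfoliated form this goes back to McDuff \cite{McD91}; it was used in non-compact $4$-manifolds by Albers, Bramham and Wendl \cite{ABW}, and for log-symplectic manifolds by Alboresi \cite{Alb}.
The new point is how to do without a closed form.
Arcs \emph{inside} a leaf cost no area.
So the spheres fill their own leaf with constant area, and they reach every leaf on which it accumulates.
Hence the union of the leaves filled by spheres is an open set containing the closure of each of its leaves.
In codimension $1$, an argument in the style of Dippolito \cite{Dip} shows that such a set, if it is not everything, has in its boundary a compact leaf that is a smooth limit of compact leaves inside.
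There, the theory for closed $4$-manifolds takes over.
The area bound in case \ref{item:ruled} is thus obtained only at the end.

\begin{rmk}
Areas can really be unbounded.
Let $f$ be the translation of a rational elliptic surface by a section of infinite order.
Interpolating between a K\"ahler form and its pull-back by $f$ gives a symplectic foliation on the mapping torus.
Moving a sphere of self-intersection $0$ repeatedly around the circle produces infinitely many homology classes, so its area goes to infinity.
This example falls under case \ref{item:rational}.
\end{rmk}

\begin{rmk}
Codimension $1$ is necessary.
Reeb's foliation of $\bS^2\times\bT^2$, defined by $\dd\theta$ and $((1-\sin\theta)^2+x_1^2)\,\dd\varphi+\sin\theta\,\dd x_1$, has spherical leaves and a torus leaf.
Its product with $\bT^2$ is a codimension $2$ symplectic foliation having both $\bS^2\times\bT^2$ and $\bT^4$ as leaves.
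On the other hand, we use positivity of intersections in an essential way, and we make no claim for leaves of dimension greater than $4$.
We also do not claim that $\pi$ is smooth along its singular fibers.
\end{rmk}


\subsection{Reeb stability and Novikov's theorem}

The first consequence is a global stability statement in which the given leaf may be non-compact, or have arbitrarily large first Betti number.

\begin{cor}
\label{cor:reeb}
Under the assumptions of Theorem~\ref{thm:main}, every leaf contains an embedded symplectic sphere of non-negative self-intersection, and $\pi_1(M)$ is the fundamental group of a closed orientable $3$-manifold.
In particular, if one compact leaf of a symplectic foliation on $M$ is rational or ruled, then all compact leaves are.
\end{cor}

The second one contrasts with the examples in \cite{Mei,Ven}.

\begin{cor}
\label{cor:novikov}
Under the assumptions of Theorem~\ref{thm:main}, suppose that some closed transversal is null-homotopic, or that some leaf is not $\pi_1$-injective.
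Then $\cF$ has a separating compact leaf, and $(\cF,\omega)$ is not strong.
This is always the case if $\pi_1(M)$ is finite.
\end{cor}


\subsection{Foliations coming from Poisson structures}

It is an old problem to decide which foliations carry a leafwise symplectic form; see \cite{HMS,Ber01}.
Bertelson proved an h-principle for a class of foliations of open manifolds \cite{Ber02}, and showed that open leaves alone are not enough for it \cite{Ber01}.
Theorem~\ref{thm:main} solves the problem in the following situation, where the assumptions are purely topological.

\begin{thm}
\label{thm:realization}
Let $M$ be spin, and let $\cF$ be a foliation of $M$ with a leaf diffeomorphic to $\bS^2\times\Sigma_g$, where $\Sigma_g$ is a closed oriented surface of genus $g\geq1$.
Then $\cF$ carries a leafwise symplectic form if and only if it is the pull-back of a smooth foliation of a closed $3$-manifold under an oriented $\bS^2$-bundle.
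\end{thm}

This obstruction is not of a formal nature, and it cannot be seen on any individual leaf.

\begin{prop}
\label{prop:example}
There is a foliation of a closed spin $5$-manifold with no leafwise symplectic form, although:
\begin{enumerate}
    \item its tangent bundle has a complex structure, and each leaf admits a symplectic form;
    \item it has exactly one compact leaf, on which all other leaves accumulate, and some closed $2$-form on the ambient manifold is leafwise symplectic near this leaf.
\end{enumerate}
\end{prop}

\paragraph*{Outline.}
Section~\ref{sec:preliminaries} recalls what we need about pseudo-holomorphic spheres and proves a lemma on open saturated sets.
Section~\ref{sec:one_leaf} describes the family of spheres inside one leaf.
In Section~\ref{sec:all_leaves} we propagate it to all leaves and prove Theorem~\ref{thm:main}.
Lastly, Section~\ref{sec:applications} contains the applications.


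\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Spheres in symplectic $4$-manifolds}

Let $(X,\omega)$ be a connected symplectic $4$-manifold without boundary, and $J$ a tame almost complex structure.
By a \textbf{$J$-sphere} we mean a non-constant $J$-holomorphic map $\bS^2\to X$, or its image.
Each one is a cover of a simple one.
We use the following standard facts, for which we refer to \cite{MS,Wen}.

\begin{enumerate}[label=(F\arabic*)]
    \item\label{fact:adjunction} A simple $J$-sphere of class $B$ satisfies $B\cdot B=c_1(B)-2+2\delta$, where $\delta\geq0$ is an integer that vanishes exactly when the sphere is embedded.
    Two simple $J$-spheres with distinct images meet in finitely many points.
    Each point counts positively, and it counts as $1$ only if it is transverse.

    \item\label{fact:automatic} An embedded $J$-sphere $C$ with $C\cdot C\in\{-1,0\}$ is Fredholm regular \cite{Gro85,HLS}, so it persists under small perturbations of $J$.
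    Let $J_t$ be a smooth family with $J_0=J$.
    If $C\cdot C=-1$, there is exactly one $J_t$-sphere close to $C$ for each small $t$, and it depends smoothly on $t$.
    If $C\cdot C=0$, the $J_t$-spheres close to $C$ are the spheres $\bS^2\times\{(z,t)\}$ in a smooth chart $\bS^2\times D^2\times(-\epsilon,\epsilon)$ around $C\times\{0\}$ in $X\times\bR$.

    \item\label{fact:closed} A closed $X$ contains an embedded symplectic sphere of non-negative self-intersection if and only if it is rational or ruled \cite{McD90}, and this property is invariant under symplectic deformation.
    If such a sphere has class $A$ with $A\cdot A=0$, then for every tame $J$ each point of $X$ lies on a genus zero stable $J$-holomorphic map of class $A$.

    \item\label{fact:monotonicity} Suppose that $(X,\omega,J)$ is \textbf{geometrically bounded}, i.e.\ there is a complete metric with bounded curvature and positive injectivity radius, for which $\omega$ is bounded and tames $J$ uniformly.
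    Then connected closed $J$-curves of bounded area have bounded diameter, and Gromov compactness holds for those meeting a fixed compact set \cite{Sik}.
\end{enumerate}

\begin{defn}
We call $(X,\omega,J)$ \textbf{admissible} if it is geometrically bounded and every $J$-sphere has $c_1\geq1$.
An embedded $J$-sphere of self-intersection $-1$ is called \textbf{exceptional}.
A \textbf{smooth fiber} is an embedded $J$-sphere of self-intersection $0$.
A \textbf{nodal fiber} is a union of two exceptional spheres meeting transversely in exactly one point.
A \textbf{fiber} is either of these.
\end{defn}

By \ref{fact:adjunction}, an exceptional sphere is determined by its homology class.
So there are at most countably many of them.

\begin{lem}
\label{lem:shape}
In an admissible $X$, let $u$ be a genus zero stable map of class $A$, with $A\cdot A=0$ and $c_1(A)=2$.
Then $u$ parametrizes a fiber, with multiplicity one on each component.
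\end{lem}

\begin{proof}
Since every $J$-sphere has $c_1\geq1$, there are three possibilities.
If $u$ has a single non-constant component and this is simple, then it is embedded by \ref{fact:adjunction}.
If $u$ covers twice a simple sphere of class $B$, then $c_1(B)=1$ and $B\cdot B=0$, which violates the parity in \ref{fact:adjunction}.
Otherwise, $u$ consists of two distinct simple spheres, of classes $B_1,B_2$ with $c_1(B_i)=1$.
Then $B_i\cdot B_i\geq-1$, and $B_1\cdot B_2\geq1$ because the image is connected.
As $(B_1+B_2)^2=0$, all three inequalities are equalities, and $u$ is a nodal fiber.
\end{proof}


\subsection{Leafwise spheres}

Let $(\cF,\omega)$ be a symplectic foliation on $M$, and $J$ an $\omega$-compatible complex structure on $T\cF$.
Since $M$ is compact, each leaf $L$ and its universal cover $\tL$ are geometrically bounded for the metric $\omega(\cdot,J\cdot)$.

We will often use the following local model, due to Reeb (see \cite{CC}).
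For each compact connected domain $K\subset\tL$, there is a local diffeomorphism
\begin{equation}
\label{eqn:model}
\Psi\colon K\times(-\epsilon,\epsilon)\longrightarrow M
\end{equation}
which is the covering projection on $K\times\{0\}$ and sends each slice $K\times\{t\}$ into a leaf.
It can be taken to be an embedding if $K$ projects injectively to $L$.
Pulling back by $\Psi$ gives a smooth family $(\omega_t,J_t)$ on $K$.

\begin{lem}
\label{lem:generic}
For a dense set of $J$, all leaves and their universal covers are admissible.
\end{lem}

\begin{proof}
This is the usual transversality argument \cite[Chapter 3]{MS} with one parameter; compare \cite{PV,GNT}.
A leafwise sphere lifts to $\tL$.
In the model \eqref{eqn:model}, the leafwise spheres near it are $J_t$-spheres in $K$, with $t$ free.
A simple sphere has an injective point, and $J$ can be perturbed in a small neighborhood of its image in $M$ without affecting the rest of the sphere.
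Hence the universal moduli space of simple leafwise spheres is cut out transversely.
For generic $J$, the unparametrized simple leafwise spheres with $c_1=c$ then form a manifold of dimension $(2c-2)+1$, which is empty if $c\leq0$.
So every $J$-sphere in a leaf, and therefore in a cover of a leaf, has $c_1\geq1$.
\end{proof}

We call such a $J$ \textbf{generic}.
In the next statement, the passage to $\tL$ is needed because two sheets of a sphere may lie in different plaques and come together only in the limit.

\begin{lem}
\label{lem:compactness}
Let $J$ be generic, and let $C_k$ be fibers of bounded area, each contained in some leaf.
Let $x_k\in C_k$ converge in $M$ to a point $x$, lying on the leaf $L$.
Then a subsequence of the $C_k$ Gromov-converges to the projection to $L$ of a fiber in $\tL$, and this projection contains $x$.
\end{lem}

\begin{proof}
Extend $J$ to $M\times\bS^1$ by sending the generator of the circle to a vector field transverse to $\cF$, and choose a Hermitian metric extending the leafwise one.
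Gromov's compactness theorem holds in any closed almost Hermitian manifold, for curves of bounded area and genus \cite{Gro85,Hum}.
So parametrizations $u_k\colon\Sigma_k\to M$ of the $C_k$ subconverge to a genus zero stable map $u\colon\Sigma\to M$ passing through $x$.
It is connected and tangent to $\cF$, hence contained in $L$.
As $\Sigma$ is simply connected, $u$ has a lift $\tilde u\colon\Sigma\to\tL$.

Choose a model \eqref{eqn:model} with $\tilde u(\Sigma)$ in the interior of $K$.
Gromov convergence provides collapsing maps $\kappa_k\colon\Sigma_k\to\Sigma$ such that the uniform distance between $u_k$ and $u\circ\kappa_k$ tends to $0$.
Using the local inverses of $\Psi$ along $\tilde u\circ\kappa_k$, for large $k$ we lift $u_k$ to a map $\tilde u_k$ into a slice $K\times\{t_k\}$, which is homologous to $\tilde u$ in $K$.

Since $\Psi$ is a local diffeomorphism and $C_k$ is a fiber, the components of $\tilde u_k$ are embedded, with the same normal bundles and mutual intersections as those of $C_k$.
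Hence $A=[\tilde u]=[\tilde u_k]$ satisfies $A\cdot A=0$ and $c_1(A)=2$.
Lemma~\ref{lem:shape} concludes.
\end{proof}


\subsection{Open saturated sets}

A subset of $M$ is \textbf{saturated} if it is a union of leaves.
The next lemma involves no symplectic geometry, and it is the only place where the global structure of codimension $1$ foliations is needed to control areas.
Its proof uses ideas from \cite{Dip}; see also \cite[Chapter 5]{CC}.

\begin{lem}
\label{lem:saturated}
Let $\cU\neq\emptyset,M$ be an open saturated set which contains the closure of each of its leaves.
Then there are a compact leaf $L$ disjoint from $\cU$, and compact leaves $L_k\subset\cU$ which are graphs over $L$ in a tubular neighborhood and converge to $L$ in the $C^\infty$-topology.
\end{lem}

\begin{proof}
Let $\phi^s$ be the flow of a vector field transverse to $\cF$.
The flow line through a boundary point of $\cU$ meets $\cU$.
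So, up to reversing the flow, there is $x_0\notin\cU$ with $\phi^s(x_0)\in\cU$ for all small $s>0$.
Let $L$ be its leaf.
By holonomy, every $x\in L$ has the same property, and we set
\[
\ell(x)=\sup\{\,r \mid \phi^s(x)\in\cU\text{ for all } 0<s<r\,\}\in(0,\infty].
\]

\smallskip
\emph{Step 1: $\ell$ tends to zero at infinity in $L$.}
Take finitely many compact charts $D\times I$, in which the sets $D\times\{t\}$ are plaques and the sets $\{z\}\times I$ are flow segments.
Choose them so that slightly smaller charts still cover $M$.
In each chart, $\cU$ is of the form $D\times O$ with $O\subset I$ open.
Each plaque of $L$ meeting the smaller chart lies at the lower endpoint of a component of $O$.

If this plaque has a point $x$ in the smaller chart with $\ell(x)\geq\epsilon$, then the length of that component is bounded below by a positive constant depending only on $\epsilon$.
There are finitely many such components.
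Hence $\{\ell\geq\epsilon\}$ is covered by finitely many plaques, and is relatively compact in $L$.

\smallskip
\emph{Step 2: $L$ is compact.}
Fix $\epsilon>0$ such that flow segments of length $\epsilon$ starting in a smaller chart stay in the interior of the larger one.
If $L$ is not compact, Step 1 gives a proper ray $c\colon[0,\infty)\to L$ with $\ell(c(r))<\epsilon$ for all $r$, and $\ell(c(r))\to0$.

Whenever $c(r)$ is in a smaller chart, the open flow segment of length $\ell(c(r))$ issuing from it projects onto an entire component $(t_1,t_2)$ of $O$, and $D\times(t_1,t_2)$ is foliated as a product.
So, going from chart to chart, we can lift $c$ to a path
\[
c'(r)=\phi^{s(r)}(c(r)),\qquad 0<s(r)<\ell(c(r)),
\]
contained in a single leaf of $\cU$.
The distance in $M$ between $c(r)$ and $c'(r)$ tends to $0$.
Hence this leaf accumulates on the compact set $M\setminus\cU$, against our assumption.

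\smallskip
\emph{Step 3: compact leaves converging to $L$.}
Parametrize the transversal at $x_0$ by $s\mapsto\phi^s(x_0)$.
As $L$ is compact, its holonomy is generated by finitely many increasing maps $h_1,\ldots,h_m$, defined near $0$.
We obtain them from the transition maps of a finite cover of $L$ by foliated charts, normalized along a maximal tree in the nerve.
A small common fixed point of the $h_i$ then lies on a compact leaf which is a graph over $L$, and these graphs converge smoothly to $L$ as the fixed point tends to $0$.

For small $t>0$, let $t_*$ be the infimum of the points of $(0,t]$ which lie on the same leaf as $t$.
The closure of this leaf is in $\cU$, so $t_*>0$.
No $h_i^{\pm1}$ can decrease $t_*$, since it would then send points of the leaf below $t_*$.
Hence $t_*$ is a common fixed point.
Letting $t\to0$ gives the leaves $L_k$.
\end{proof}


\section{A family of spheres in a single leaf}
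\label{sec:one_leaf}

\subsection{Following the spheres along an arc}

\begin{prop}
\label{prop:sweeping}
Let $X$ be admissible, and let $C\subset X$ be a smooth fiber, of class $A$.
\begin{enumerate}
    \item Each point of $X$ lies on exactly one fiber of class $A$.
    \item If $X$ is not compact, then $A\cdot B=0$ for all $B\in H_2(X;\bZ)$, and each $J$-sphere is contained in a fiber of class $A$.
    In particular, every fiber has class $A$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $x\in X$.
The exceptional spheres are countably many submanifolds of codimension $2$, each meeting $C$ in a finite set.
So there is a path $\gamma\colon[0,1]\to X$ from a point of $C$ to $x$ such that $\gamma([0,1))$ misses all of them.

Consider the set of those $s\in[0,1)$ for which $\gamma(s)$ lies on a smooth fiber of class $A$.
It contains $0$, and it is open by \ref{fact:automatic}.
It is also closed.
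Indeed, these fibers all have area $\omega(A)$, so by \ref{fact:monotonicity} and Lemma~\ref{lem:shape} they subconverge to fibers of class $A$; and no nodal fiber meets $\gamma([0,1))$.
The set is thus $[0,1)$, and a limit as $s\to1$ gives a fiber of class $A$ through $x$.

Two fibers of class $A$ with no common component are disjoint, by \ref{fact:adjunction} and $A\cdot A=0$.
If two nodal fibers of class $A$ share a component, then their other components are homologous exceptional spheres, hence equal.
This proves the first item.

For the second one, suppose that $A\cdot B\neq0$.
Then every fiber of class $A$ meets a fixed compact cycle representing $B$.
These fibers cover $X$ and have bounded diameter, so $X$ is bounded and complete, hence compact.

Now assume that $X$ is not compact.
Let $D$ be a simple $J$-sphere, and $C'$ the fiber of class $A$ through one of its points.
If $D$ were not a component of $C'$, we would have $A\cdot[D]>0$, which we have just excluded.
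Finally, any fiber is connected, so it is contained in a single fiber of class $A$.
Comparing the self-intersections of the components shows that the two are equal.
\end{proof}


\subsection{Descending from the universal cover}

Let $J$ be generic for $(\cF,\omega)$.

\begin{lem}
\label{lem:descent}
Let $L$ be a leaf such that $\tL$ is not compact and contains a smooth fiber.
Then each fiber of $\tL$ projects injectively onto a fiber of $L$.
Moreover, each point of $L$ lies on exactly one fiber, all fibers of $L$ have the same area, and all but countably many are smooth.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:sweeping}, the fibers of $\tL$ form a partition, and they are all homologous.
The deck transformations are $J$-holomorphic, so they permute the fibers.
One that preserves a smooth fiber restricts to a M\"obius transformation, and has a fixed point.
One that preserves a nodal fiber fixes the node.
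In both cases it is the identity.
Hence the fibers project injectively, and their images form a partition of $L$.
Each fiber of $L$ is simply connected, so it lifts to $\tL$ and is one of these images.
\end{proof}

\begin{lem}
\label{lem:positive}
If a leaf $L$ contains an embedded symplectic sphere $S$ with $S\cdot S>0$, then $\tL$ is compact.
\end{lem}

\begin{proof}
Lift $S$ to $\tL$, and perform small symplectic blow-ups at $S\cdot S$ of its points.
We get a symplectic manifold $X$ with a symplectic sphere $S'$ such that $S'\cdot S'=0$, and a class $E$ with $S'\cdot E=1$.
Choose a tame $J'$ on $X$ which makes $S'$ holomorphic and agrees with the lift of $J$ outside a relatively compact open set $O$.
We take $O$ to contain the region modified by the blow-ups.

After a small perturbation of $J'$ in $O$, all simple spheres meeting $O$ are regular, and so have $c_1\geq1$.
Those missing $O$ are $J$-spheres in $\tL$.
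Thus $X$ is admissible, and by \ref{fact:automatic} it contains a smooth fiber homologous to $S'$.
Since $S'\cdot E\neq0$, Proposition~\ref{prop:sweeping} shows that $X$ is compact.
Hence so is $\tL$.
\end{proof}


\section{Propagating the spheres to all leaves}
\label{sec:all_leaves}

We now prove Theorem~\ref{thm:main}.
Let $L_0$ be the leaf containing $S$.

\subsection{The rational case}

Suppose that some leaf has compact universal cover.
By the global Reeb stability theorem \cite[Theorem 6.1.5]{CC}, the leaves are the fibers of a fibration over $\bS^1$.
In particular $\tL_0$ is closed and simply connected, and it contains a lift of $S$.
By \ref{fact:closed} it is rational, so its Euler characteristic and signature satisfy $\chi+\sigma=4$.

The quantity $\chi+\sigma$ is multiplicative under finite covers, and it is divisible by $4$ for the almost complex manifold $L_0$.
Hence $L_0=\tL_0$.
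All leaves are symplectic deformations of $L_0$, so they are rational, and we are in case \ref{item:rational}.


\subsection{Every leaf is filled by spheres}

From now on we assume that \emph{no leaf has compact universal cover}.
Then $S\cdot S=0$ by Lemma~\ref{lem:positive}.
Choose a compatible complex structure on $T\cF$ for which $S$ is holomorphic, and perturb it to a generic $J$.
By \ref{fact:automatic}, $L_0$ still contains a smooth fiber.

Let $\cU\neq\emptyset$ be the union of the leaves that contain a smooth fiber.
By Lemma~\ref{lem:descent}, a leaf $L$ is in $\cU$ if and only if $\tL$ contains a smooth fiber.
Moreover, each $x\in\cU$ lies on a unique fiber $C_x$, and the function
\[
a\colon\cU\longrightarrow(0,\infty),\qquad a(x)=\int_{C_x}\omega
\]
is constant along each leaf.

\begin{lem}
\label{lem:open}
The set $\cU$ is open, and $a$ is continuous on it.
\end{lem}

\begin{proof}
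Let $C$ be a smooth fiber in a leaf $L$.
Take an embedded model \eqref{eqn:model} where $K$ is a tubular neighborhood of a lift of $C$.
By \ref{fact:automatic}, each nearby slice contains a smooth fiber, which can be chosen to depend smoothly on $t$.
So the statement holds along a transversal through a point of $C$.
Both $\cU$ and $a$ are invariant under holonomy, so it holds near every point of $L$.
\end{proof}

\begin{lem}
\label{lem:bounded_limit}
If $x_k\in\cU$ converge to $x\in M$ and $a(x_k)$ is bounded, then $x\in\cU$.
In particular, $\cU$ contains the closure of each of its leaves.
\end{lem}

\begin{proof}
Let $L$ be the leaf of $x$, and fix a foliated chart around $x$.
The exceptional spheres of $\tL$ project to a set of measure zero in $L$.
Choose a point $y$ in the plaque of $x$ outside this set, and points $y_k\to y$ in the plaques of the $x_k$.

The fibers $C_{y_k}$ have area $a(x_k)$.
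By Lemma~\ref{lem:compactness}, some fiber of $\tL$ passes through a lift of $y$.
It is smooth by the choice of $y$, so $L\subset\cU$.
The last statement follows because $a$ is constant on leaves.
\end{proof}

\begin{prop}
\label{prop:everything}
We have $\cU=M$.
Consequently, $a$ is bounded.
\end{prop}

\begin{proof}
Suppose that $\cU\neq M$.
By Lemmas~\ref{lem:open} and~\ref{lem:bounded_limit}, we can apply Lemma~\ref{lem:saturated}.
We get a compact leaf $L$ outside $\cU$, and graphs $L_k\subset\cU$ converging smoothly to it.
Identifying $L_k$ with $L$, we obtain symplectic forms $\omega_k\to\omega|_L$.
Fix $k$ so large that $\omega_k$ tames $J|_L$.

The closed manifold $(L,\omega_k)$ contains an embedded symplectic sphere, of class $A$ with $A\cdot A=0$ and $c_1(A)=2$.
By \ref{fact:closed}, each point of $L$ lies on a genus zero stable $J$-holomorphic map of class $A$.
By Lemma~\ref{lem:shape} this is a fiber, and it is smooth if the point lies on no exceptional sphere.
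Hence $L\subset\cU$, a contradiction.

The function $a$ is then continuous on the compact manifold $M$, hence bounded.
\end{proof}


\subsection{The space of fibers}

The fibers now form a partition of $M$.
Let $\pi\colon M\to N$ be the quotient map.
Since $a$ is bounded, Lemmas~\ref{lem:compactness} and~\ref{lem:descent} and the uniqueness of $C_x$ give:
\begin{equation}
\label{eqn:continuity}
x_k\to x\text{ in }M\quad\Longrightarrow\quad C_{x_k}\to C_x\text{ in the Gromov topology.}
\end{equation}
The limit has multiplicity one, so the convergence is smooth and single-sheeted away from the node of $C_x$, if there is one.
By \eqref{eqn:continuity}, the equivalence relation defining $N$ is closed, so $N$ is compact and Hausdorff.
A limit of nodal fibers is nodal, so the set $\Delta\subset N$ of nodal fibers is closed.

\smallskip

Let $C$ be a smooth fiber.
Applying \ref{fact:automatic} in an embedded model \eqref{eqn:model}, we get a smooth chart $\bS^2\times D^2\times(-\epsilon,\epsilon)$ of $M$ around $C$.
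In this chart, the spheres are fibers and the last coordinate defines $\cF$.
These charts make $N\setminus\Delta$ a smooth foliated $3$-manifold, over which $\pi$ is a smooth bundle.

\smallskip

Let now $C=E_1\cup E_2$ be a nodal fiber.
Since it is simply connected, it also has an embedded model \eqref{eqn:model} around it.
Choose $x\in E_1\setminus E_2$, and a small open $3$-disk $T=D^2\times(-\epsilon,\epsilon)$ through $x$, transverse to $E_1$, with $D^2\times\{t\}$ contained in the slice $K\times\{t\}$.

If $T$ is small enough, each fiber meets it at most once, and transversely.
Otherwise there would be fibers converging to $C$ with two intersection points, or with a tangency, tending to $x$.
This contradicts the smooth single-sheeted convergence near $x$.
By transversality and \eqref{eqn:continuity}, the union of the fibers meeting $T$ is open.
The same holds for each open subset of $T$.
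Hence $\pi|_T$ is a homeomorphism onto an open subset of $N$, and it is a foliated chart.

By \ref{fact:automatic}, the spheres $E_i$ extend to smooth families of exceptional spheres $E_i^t\subset K\times\{t\}$, and $E_1^t\cup E_2^t$ is a nodal fiber.
By \eqref{eqn:continuity} and the uniqueness in \ref{fact:automatic}, these are the only nodal fibers close to $C$.
So, after shrinking $T$, the set $\Delta$ is the graph of a smooth map $t\mapsto z(t)\in D^2$ in this chart.

\smallskip

We have shown that $N$ is a closed topological $3$-manifold with a topological foliation $\cG$, and that $\Delta$ is a link transverse to $\cG$.
The leaves of $\cF$ are the preimages of those of $\cG$, because the fibers of $\pi$ are connected and tangent to $\cF$.
The coorientation of $\cF$ induces one of $\cG$.
The complex orientations of leaves and fibers orient the leaves of $\cG$, and hence $N$.
We are therefore in case \ref{item:ruled}, and this proves Theorem~\ref{thm:main}.
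\hfill\qedsymbol


\section{Applications}
\label{sec:applications}

\subsection{Reeb stability and Novikov's theorem}

In case \ref{item:ruled}, the map $\pi$ is proper, and so is its restriction $L\to\pi(L)$ to each leaf, for the leaf topologies.
Its fibers are simply connected finite polyhedra.
By Smale's Vietoris theorem for homotopy \cite{Sma}, a proper surjection between connected manifolds with such fibers induces an isomorphism of fundamental groups.
Hence
\begin{equation}
\label{eqn:pi1}
\pi_1(M)\cong\pi_1(N),\qquad \pi_1(L)\cong\pi_1(\pi(L)).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:reeb}]
In case \ref{item:rational}, the leaves are rational and $\pi_1(M)\cong\bZ\cong\pi_1(\bS^1\times\bS^2)$.
In case \ref{item:ruled}, every leaf contains a smooth fiber, and \eqref{eqn:pi1} applies.
The statement about compact leaves follows from \ref{fact:closed}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:novikov}]
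In case \ref{item:rational}, the leaves are simply connected and every closed transversal has non-zero degree over $\bS^1$.
So we are in case \ref{item:ruled}.
By \eqref{eqn:pi1}, the foliation $\cG$ has a null-homotopic closed transversal or a leaf which is not $\pi_1$-injective.
By Novikov's theorem, in the version for topological foliations due to Solodov \cite{Sol}, it has a Reeb component.

The preimage of this component is a compact domain bounded by a leaf $L$ of $\cF$.
If $\omega$ had a closed extension, Stokes' theorem would give $\int_L\omega^2=0$, which is absurd.

Lastly, a foliation of a closed manifold always has a closed transversal.
If $\pi_1(M)$ is finite, some iterate of it is null-homotopic.
\end{proof}


\subsection{Existence and non-existence of leafwise symplectic forms}
\label{sec:realization}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Suppose that $\cF$ carries a leafwise symplectic form.
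By results of Li--Liu \cite{LL} and Lalonde--McDuff \cite{LM}, based on work of Taubes, every symplectic form on $\bS^2\times\Sigma_g$ admits an embedded symplectic sphere of self-intersection $0$.
So Theorem~\ref{thm:main} applies, and case \ref{item:rational} is excluded because $g\geq1$.
Since $M$ is spin and $\cF$ is cooriented, the leaves are spin, and they contain no sphere of self-intersection $-1$.
Hence $\Delta=\emptyset$, and $\pi$ is a smooth oriented $\bS^2$-bundle with $\cF=\pi^*\cG$.

Conversely, let $\cF=\pi^*\cG$ for a smooth oriented $\bS^2$-bundle $\pi\colon M\to N$.
Then $N$ is oriented and $\cG$ is cooriented, so there is a $2$-form $\tau$ on $N$ which is positive on $T\cG$.
The vertical Euler class is non-zero on the fibers.
Hence Thurston's construction \cite{Thu76} gives a closed $2$-form $\eta$ on $M$ which is positive on each fiber.
The form $\eta+\lambda\,\pi^*\tau$ is closed on the leaves of $\cF$, because the leaves of $\cG$ are surfaces.
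By compactness of $M$, it is non-degenerate on $T\cF$ for all large $\lambda>0$.
\end{proof}

The second half of this proof works for any oriented $\bS^2$-bundle over any cooriented foliation of a closed oriented $3$-manifold.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Use coordinates $(r,\theta,\varphi)$ on $\bT^3=(\bR/\bZ)^3$.
Let $f\colon\bR/\bZ\to[0,1]$ be a smooth function vanishing only at $0$ and equal to $1$ near $1/2$.
The form $(1-f(r))\,\dd r+f(r)\,\dd\theta$ defines a foliation of $\bT^3$.
Its only compact leaf is $\{r=0\}$, and all other leaves spiral towards it.

Pull this foliation back to $M_0=\bS^2\times\bT^3$.
Consider the closed transversal $\{\mathrm{pt}\}\times\{r=1/2,\ \varphi=0\}$.
It has a neighborhood $\bS^1_\theta\times B^4$ in which the foliation is given by $\dd\theta$.
Replace this neighborhood with $\bS^1_\theta\times(Z\setminus\mathring B^4)$, still foliated by $\dd\theta$, where
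\[
Z=\bT^4\,\#\,(\bS^2\times\bS^2).
\]
Call $(M,\cF)$ the result.

The manifold $Z$ is spin, with $\chi(Z)=2$ and $\sigma(Z)=0$.
So the standard framing of $TB^4$ along $\partial B^4$ extends to a framing of $Z\setminus\mathring B^4$.
Indeed, it extends over the complement of a point because $Z$ is sp, and the remaining obstruction in $\pi_3(SO(4))$ is determined by $\chi(Z)-2$ and $\sigma(Z)$.
Thus the complex structure and the spin structure of the foliation on $M_0$ extend over the new piece.

The only compact leaf of $\cF$ is $\bS^2\times\bT^2$, and the others still accumulate on it.
They are open almost complex manifolds, so each of them has a symplectic form by Gromov's h-principle \cite{Gro86}.
There is a smooth map $M\to M_0$ which is the identity outside the modified region.
Pulling back $\omega_{\bS^2}+\dd\theta\wedge\dd\varphi$ by it gives a closed $2$-form that is leafwise symplectic near the compact leaf.

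By van Kampen's theorem, $\pi_1(M)\cong\bZ^3*_{\bZ}(\bZ\times\bZ^4)$, and this group contains $\bZ^4$.
The fundamental group of a closed orientable $3$-manifold is a free product of finite groups, copies of $\bZ$, and groups of cohomological dimension $3$, so it does not contain $\bZ^4$.
By Theorem~\ref{thm:realization}, $\cF$ has no leafwise symplectic form.
\end{proof}


\end{document}
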